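# The round complexity of diffusion sampling and of parallel search

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to constant factors, how many adaptive rounds two oracle problems need when polynomially many queries are allowed per round.

Sampling a Gaussian smoothing of a distribution on $[-1,1]^d$ from $L^2$-accurate scores takes $\Theta(\sqrt{d/\log d})$ rounds. The previous bounds in this model were $\Omega((d/\log d)^{1/3})$ and $\widetilde O(d)$.

Finding a maximal independent set in a general independence system on $n$ elements takes $\Theta(\sqrt{n/\log n})$ rounds. This closes the gap between the bounds $\Omega((n/\log n)^{1/3})$ and $O(\sqrt n)$ of Karp, Upfal and Wigderson.

The first result grows out of the method of Anari, Gao and Rubinstein for parallel sampling via counting.

## 1. Introduction

Throughout, an algorithm is randomized and works in rounds. In each round it submits at most $Q$ queries, which may depend on all earlier answers. Computation between rounds is unrestricted.

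### 1.1 Diffusion sampling

We use the model of Xun and Price [XP26] and Kou and Wang [KW26]. Fix a constant $\gamma>0$. The target is $\pi=\mu*N(0,\gamma^2I)$, where $\mu$ is an unknown distribution on $[-1,1]^d$. Let $\pi_\sigma=\pi*N(0,\sigma^2I)$. A query $(\sigma,x)$ returns $\hat s_\sigma(x)$, where $\hat s$ is a fixed function. The oracle is **$\varepsilon$-accurate** if

$$\mathbb E_{x\sim\pi_\sigma}\|\hat s_\sigma(x)-\nabla\log\pi_\sigma(x)\|^2\le\varepsilon^2/\sigma^2\qquad\text{for all }\sigma>0.$$

For polynomial $Q$ and $1/\varepsilon$, the following was known.

* **Lower bounds.** Kou and Wang [KW26] proved that $\Omega((d/\log d)^{1/3})$ rounds are needed, even for near-isotropic targets, and noted that a polynomial gap remains. The $\widetilde\Omega(\sqrt d)$ bound of [XP26] counts queries and does not bound rounds.
* **Upper bounds.** Sequential samplers use $\widetilde O(d)$ rounds [BDDD24]. The particular hard family of [KW26] can be sampled in $\widetilde O(d^{5/6})$ rounds. With a stronger oracle, Hu et al. [HDSA25] achieved $\widetilde O(d^{2/3})$ rounds and Anari et al. [ABC+25] achieved $\sqrt d\,\mathrm{polylog}(d)$. These two results need exact or pointwise-accurate denoisers.

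**Theorem 1.** There are $c,C>0$, depending only on $\gamma$, such that the following hold for all sufficiently large $d$.

**(a)** Let $Q\ge d^4$ and $\varepsilon\le c/\sqrt{\ln d}$. There is an algorithm with at most $C(1+\sqrt{d/\ln Q})$ rounds whose output is within total variation distance $0.01$ of $\pi$, for every $\mu$ and every $\varepsilon$-accurate oracle.

**(b)** Let $Q\ge d$ and $\varepsilon\ge 1/Q$. There is a random pair $(\mu,\hat s)$ with the following property. For every algorithm with fewer than $\lfloor c\sqrt{d/\ln Q}\rfloor$ rounds, with probability at least $1-1/Q$ over the pair, $\hat s$ is $\varepsilon$-accurate and the output law has total variation distance at least $1-1/Q$ from $\pi$.

If $Q=\mathrm{poly}(d)$, then with probability $1-o(1)$ the target in (b) also has mean of norm at most $1/d$, and covariance within $1/d$ of $(1+\gamma^2)I$ in operator norm.

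Thus the round complexity is $\Theta(\sqrt{d/\log d})$ for polynomial $Q\ge d^4$ and inverse-polynomial $\varepsilon$. Like the bounds of [XP26, KW26], part (b) uses the permitted score error and makes no claim about exact scores. The separate $\Omega(d)$ bound of [KW26] concerns exponentially ill-conditioned boxes, which lie outside this target class.

### 1.2 Parallel search

An *independence system* is a nonempty family of subsets of $[n]$, called independent sets, that is closed under taking subsets. A query asks whether a given set is independent. The goal is to find an inclusion-maximal independent set.

Karp, Upfal and Wigderson [KUW88] introduced this problem as the parallel version of reducing search to decision. They proved that $O(\sqrt n)$ rounds suffice and that $\Omega((n/\log(nQ))^{1/3})$ rounds are necessary. For matroids, Khanna, Putterman and Song [KPS25] broke the $\sqrt n$ barrier with an $\widetilde O(n^{7/15})$-round algorithm. For general systems, to our knowledge, neither bound had been improved.

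**Theorem 2.** Let $n$ be sufficiently large.

**(a)** If $Q\ge n^4$, a maximal independent set can be found in $O(1+\sqrt{n/\ln Q})$ rounds with probability $1-e^{-\Omega(n)}$.

**(b)** If $Q\ge n$, every algorithm with fewer than $\lfloor\frac19\sqrt{n/\ln Q}\rfloor$ rounds succeeds with probability at most $Q^{-2}$ on some independence system.

In particular, general independence systems need polynomially more rounds than matroids.

### 1.3 Ideas

Anari, Gao and Rubinstein [AGR24] studied sampling from $[q]^n$ with a counting oracle. For Theorem 1 we use both halves of their method.

**Guess and verify.** Their algorithm guesses the future of a random sequential process from its present state and verifies the guesses in parallel. A pinning lemma charges failed guesses to a telescoping potential. For diffusions, guessing with a frozen drift appears in [HDSA25], and accepting whole sequences of guesses appears in [ABC+25].

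We end each guess at a stopping time, when it has spent $\Theta(\log Q)$ units of relative entropy. One round of rejection sampling can pay that cost, and the telescoping argument remains valid at stopping times.

**A ladder of random codes.** Following [KUW88], the lower bound of [AGR24] uses $L$ random codes of increasing rates, and each round exposes only one of them. There and in [KW26], each code has its own $d/L$ coordinates. The evidence for each code then fluctuates by about $\sqrt{d/L}$. The gaps between log-sizes of consecutive codes must exceed this fluctuation. So $L\sqrt{d/L}\lesssim d/L$, which gives $L\lesssim d^{1/3}$.

We place all the codes on the same coordinates so that their fluctuations cancel. Gaps of $O(\log Q)$ then suffice. For diffusion this requires a concatenated code in which every inner block carries one bit of every level. The cancellation comes from a distribution-free inequality, Lemma 4.

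We also borrow likelihood-ratio tests inside the oracle [XP26, KW26], truncated soft covering [HV93], conditioning on a planted path in a tree [LPP95], and random monotone DNFs [Tal96].

## 2. Preliminaries

### 2.1 Denoisers

Let $T=\gamma^{-2}$, $X\sim\mu$, and $Y_t=tX+W_t$, where $W$ is an independent standard Brownian motion. Then $Y_T/T\sim\pi$. Put $m(t,y)=\mathbb E[X\mid Y_t=y]$.

For $t=1/(\gamma^2+\sigma^2)$, Tweedie's formula gives $\nabla\log\pi_\sigma(x)=t\,(m(t,tx)-x)$. A score oracle is therefore the same as an estimate $\hat m(t,y)$ for $0<t<T$. It is $\varepsilon$-accurate exactly when

$$\operatorname{err}(t):=\mathbb E\|\hat m(t,Y_t)-m(t,Y_t)\|^2\le\varepsilon^2\Big(\frac1t+\frac1{T-t}\Big)\qquad(0<t<T).\tag{1}$$

From now on the task is to sample $Y_T$ using $\hat m$.

### 2.2 One level per round

The following standard argument serves both lower bounds.

**Lemma 3.** Let $O$ be a random oracle, and let $\mathcal F_0\subseteq\dots\subseteq\mathcal F_{L-1}$ be $\sigma$-fields. Suppose that for each $1\le a<L$ there is an $\mathcal F_a$-measurable oracle $O_a$ such that, for every fixed query $y$,

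$$\Pr[O(y)\ne O_a(y)\mid\mathcal F_{a-1}]\le1/B.$$

Fix the random seed of an algorithm with at most $L-1$ rounds. Except with probability $(L-1)Q/B$, its output equals an $\mathcal F_{L-1}$-measurable random variable.

*Proof.* Simulate the algorithm, answering round $a$ with $O_a$. By induction, the simulated queries of round $a$ are $\mathcal F_{a-1}$-measurable, and the simulated output is $\mathcal F_{L-1}$-measurable. Each simulated answer differs from the answer of $O$ with probability at most $1/B$. If none differs, the real and simulated runs coincide. ∎

## 3. The sampler: proof of Theorem 1(a)

We use two standard filtering facts [LS01, Ch. 7; EM22].

* $M_t:=m(t,Y_t)$ equals $\mathbb E[X\mid (Y_s)_{s\le t}]$, so it is a bounded martingale.
* $Y_t-\int_0^tM_s\,ds$ is a Brownian motion in the filtration of $Y$.

Orthogonality of martingale increments gives our form of the pinning lemma. For any stopping times $0=\tau_0\le\tau_1\le\dots\le T$,

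$$\sum_j\mathbb E\|M_{\tau_{j+1}}-M_{\tau_j}\|^2\le\mathbb E\|M_T-M_0\|^2\le d.\tag{2}$$

### Discretization

Let $\delta=1/300$, $N=\lceil Td/\delta^2\rceil$, $\eta=T/N$ and $t_k=k\eta$. For large $d$ we have $\delta^2/(2d)\le\eta\le\delta^2/d$.

For a path $(y_0,\dots,y_N)$, put $b_0=0$ and $b_k=\hat m(t_k,y_k)$ for $0<k<N$. The *oracle chain* is

$$y_0=0,\qquad y_{k+1}\sim N(y_k+\eta b_k,\ \eta I).$$

The *true path* is $y_k=Y_{t_k}$. On the true path let $\Delta_k=b_k-M_{t_k}$. By (1), if $c$ is small enough,

$$\sum_{k<N}\mathbb E\|\Delta_k\|^2\le d+\frac{2\varepsilon^2(1+\ln N)}\eta\le2d.\tag{3}$$

Apply Girsanov's theorem on each step and use the chain rule for relative entropy. The relative entropy of the true path with respect to the oracle chain is at most

$$\frac12\sum_{k<N}\int_{t_k}^{t_{k+1}}\mathbb E\|M_t-b_k\|^2dt=\frac12\sum_{k<N}\int_{t_k}^{t_{k+1}}\big(\mathbb E\|M_t-M_{t_k}\|^2+\mathbb E\|\Delta_k\|^2\big)dt\le\frac{3\eta d}2.$$

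By Pinsker's inequality, the two path laws are within total variation distance $\delta$.

### Segments

Let $\kappa=\frac18\ln Q$. Choose an integer $H$ with $\sqrt{T\kappa/d}\le\eta H\le2\sqrt{T\kappa/d}$.

Cut any path into consecutive segments, the first starting at $0$. A segment starting at $s$ ends at the least $u>s$ such that

$$u=N,\qquad\text{or}\qquad u=s+H,\qquad\text{or}\qquad u<N\ \text{ and }\ \eta\sum_{i=s}^{u}\|b_i-b_s\|^2>\kappa .$$

The endpoints are stopping times. By minimality of $u$,

$$\eta\sum_{i=s}^{u-1}\|b_i-b_s\|^2\le\kappa.\tag{4}$$

We count the segments of the true path. At most $1+N/H$ of them end for one of the first two reasons. If $S$ segments end for the third reason, then

$$\kappa S\le3\eta\sum_{\text{segments }(s,u]}\ \sum_{s<i\le u,\ i<N}\big(\|\Delta_i\|^2+\|\Delta_s\|^2+\|M_{t_i}-M_{t_s}\|^2\big).$$

By (3), the first two terms have expected totals at most $2d$ and $2Hd$.

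For the third term, the event $\{s<i\le u\}$ is determined by time $t_i$. By conditional Jensen's inequality, replacing $M_{t_i}$ by $M_{t_u}$ can only increase the expectation. So by (2) the expected total is at most $Hd$.

Hence the expected number of segments is at most

$$1+\frac T{\eta H}+\frac{15\eta Hd}\kappa\le R:=1+31\sqrt{Td/\kappa}.$$

### Sampling one segment in two rounds

Given $y_s$, obtain $b_s$ in one round. Draw $J=\lfloor Q/N\rfloor$ independent *drafts* of the rest of the path with frozen drift:

$$y_{i+1}=y_i+\eta b_s+g_i,\qquad g_i\sim N(0,\eta I).$$

In a second round, evaluate all the $b_i$ on all the drafts. Cut each draft at its endpoint $u$.

The density of the oracle chain's segment with respect to the draft segment is

$$\Lambda=\exp\sum_{i=s}^{u-1}\Big(\langle b_i-b_s,g_i\rangle-\frac\eta2\|b_i-b_s\|^2\Big).$$

Under the draft law, $\mathbb E\Lambda=1$. By (4), $\Lambda^2$ is at most $e^\kappa$ times the same exponential martingale formed with $2(b_i-b_s)$. Thus $\mathbb E\Lambda^2\le e^\kappa$.

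Let $K=\sqrt Q$. Accept each draft independently with probability $\min(1,\Lambda/K)$, and keep the first accepted draft. Abort if none is accepted.

Put $\alpha=\mathbb E(\Lambda-K)_+\le e^\kappa/K=Q^{-3/8}$. A draft is accepted with probability $(1-\alpha)/K$. An accepted draft has density $\min(\Lambda,K)/(1-\alpha)$, so its law is within $\alpha$ of the correct one. The total variation error for one segment is therefore at most $Q^{-3/8}+e^{-J/(2K)}$.

### The algorithm

Generate segments one after another and output $y_N$. Abort if more than $R/\delta$ segments are needed.

There are at most $N=O(Q^{1/4})$ segments, and $J/K=\Omega(Q^{1/4})$. So the segment errors sum to at most $\delta$ for large $d$. Without the cap on segments, the generated path can therefore be coupled to equal the true path with probability at least $1-2\delta$.

By Markov's inequality, the true path exceeds the cap with probability at most $\delta$. The total error is at most $3\delta=0.01$, and the number of rounds is at most $2R/\delta$. ∎

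## 4. An inequality for averages of likelihood ratios

**Lemma 4.** Let $V_1,V_2,\dots$ be i.i.d. positive random variables with finite support and mean $1$. Define

$$Z_h=2^{-h}\sum_{i\le2^h}V_i,\qquad\xi_h=\ln\frac{Z_{h-1}}{Z_h},\qquad\mathbb E^*[F]=\mathbb E[V_1F].$$

**(a)** There are $\alpha_h\ge0$ with $\sum_{h\ge1}\alpha_h\le260$ such that $\mathbb E^*e^{(\xi_h-\xi_{h+1})/4}\le1+\alpha_h$ for all $h\ge1$.

**(b)** For all $h\ge 1$, $\ \mathbb E^*e^{-\xi_h/2}\le\big(1+2^{(h-1)/2}\,\mathbb E\sqrt{V_1}\big)/\sqrt2$.

*Proof.* Fix $h$. Write $U=Z_{h-1}$ and $Z=Z_h=(U+U')/2$, where $U'$ is an independent copy of $U$. Put $\beta=(U-U')/(U+U')$, so that $e^{\xi_h}=U/Z=1+\beta$.

By exchangeability, $\mathbb E^*f(U,U')=\mathbb E[Uf(U,U')]$ for every $f$. Also, $(Z,\beta)$ and $(Z,-\beta)$ have the same law under $\mathbb E$.

Let $\psi(\beta)=\frac12(\sqrt{1+\beta}+\sqrt{1-\beta})$. From $2\psi^2=1+\sqrt{1-\beta^2}$ we get

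$$\psi\le1-\beta^2/8,\qquad\sqrt2\,\psi\le1+\tfrac12\sqrt{1-\beta^2}.$$

*A telescoping potential.* Let $g_h=\mathbb E\sqrt{Z_h}-\mathbb E\sqrt{Z_{h-1}}$. Then

$$g_h=\mathbb E[\sqrt Z(1-\psi(\beta))]\ge\tfrac18\mathbb E[\sqrt Z\beta^2],\qquad\sum_{h\ge1}g_h\le1.\tag{5}$$

Let $\zeta_h=\mathbb E[\sqrt U;\,U>4]$. On the event $\{U>4,\ U'\le2\}$ we have $\beta\ge1/3$ and $Z\ge U/2$. Since $\Pr[U'\le2]\ge1/2$, (5) gives

$$\zeta_h\le144\sqrt2\,g_h\le204\,g_h.$$

*Three exponential moments.* Put $\phi_h=\xi_h-\ln2\cdot\mathbf 1[Z_h>4]$. By the symmetry of $\beta$ and by (5),

$$\mathbb E^*e^{\phi_h}=\mathbb E\big[Z(1+\beta^2)\,2^{-\mathbf 1[Z>4]}\big]\le1+\mathbb E[Z\beta^2;\,Z\le4]\le1+16g_h.$$

Next, $Z\sqrt{1-\beta^2}=\sqrt{UU'}$, and $Z>4$ implies $\max(U,U')>4$. Since $\mathbb E\sqrt{U'}\le1$,

$$\mathbb E^*e^{-\phi_h/2}=\mathbb E\big[Z\psi(\beta)\,2^{\mathbf 1[Z>4]/2}\big]\le1+\tfrac12\mathbb E[\sqrt{UU'};\,Z>4]\le1+\zeta_h.$$

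Finally, put $\chi_h=\ln2\cdot\mathbf 1[4<Z_h\le8]$. Then

$$\mathbb E^*e^{\chi_h}=1+\mathbb E[Z_h;\,4<Z_h\le8]\le1+3\zeta_{h+1}.$$

*Proof of (a).* Since $Z_h\le2Z_{h+1}$, we have $\xi_h-\xi_{h+1}\le\phi_h+\chi_h-\phi_{h+1}$. The weighted AM–GM inequality gives

$$e^{(\xi_h-\xi_{h+1})/4}\le\tfrac14e^{\phi_h}+\tfrac14e^{\chi_h}+\tfrac12e^{-\phi_{h+1}/2}.$$

So (a) holds with $\alpha_h=4g_h+255g_{h+1}$.

*Proof of (b).* We have

$$\mathbb E^*e^{-\xi_h/2}=\mathbb E\sqrt{UZ}\le\frac{\mathbb E[U+\sqrt{UU'}]}{\sqrt2}\le\frac{1+\mathbb E\sqrt U}{\sqrt2}.$$

Subadditivity of the square root gives $\mathbb E\sqrt U\le2^{(h-1)/2}\mathbb E\sqrt{V_1}$. ∎

## 5. The diffusion lower bound: proof of Theorem 1(b)

### 5.1 The target

Let $L=\lfloor c\sqrt{d/\ln Q}\rfloor$. We may assume $L\ge1$ and $Q\ge d\ge\max(T,100)$. Set

$$B=Q^{20},\qquad\lambda=\ln B,\qquad D=10^4L,\qquad r=\lfloor\lambda\rfloor D,\qquad q=\lfloor d/r\rfloor .$$

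Let $\rho=\mathbb E\big[\cosh(y/2)/\sqrt{\cosh y}\big]$ for $y\sim N(T,T)$. Then $\rho<1$, and $\rho$ depends only on $\gamma$. Since $rD\le2\cdot10^9c^2d$, we can choose $c$ small enough that

$$2^D\rho^{\,q}\le1/10.\tag{6}$$

Divide the first $rq$ coordinates into $r$ *blocks* of length $q$. Give block $j$ a *pad length* $o_j\in\{D+1,\dots,2D\}$, using each value exactly $\lfloor\lambda\rfloor$ times.

The instance consists of two independent random objects.

* **Inner codes.** Block $j$ has a uniformly random function $x_j:\{0,1\}^{L+o_j}\to\{\pm1\}^q$.
* **Outer code.** Take the rooted tree of depth $L$ in which each node of depth $a-1$ has $N_a=B^{1050a}$ children. Give each non-root node an independent uniform label in $\{0,1\}^r$.

Let $\mathcal F_a$ be generated by the inner codes and the labels of depth at most $a$.

Consider a node $v$ of depth $a$, with labels $z_1,\dots,z_a$ on its path from the root. Define a distribution $P_v$ on $\{\pm1\}^d$ as follows. Independently for each $j$, extend the string $z_{1j}\cdots z_{aj}$ by uniform bits to an *index* of length $L+o_j$. Put the image of this index under $x_j$ in block $j$. Fill the remaining $d-rq$ coordinates with uniform signs.

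Averaging over the label of a child $v'$ of $v$ gives

$$\mathbb E[P_{v'}\mid\mathcal F_a]=P_v.\tag{7}$$

Let $\mu_a$ be the average of $P_v$ over the nodes of depth $a$. **The target is $\mu=\mu_L$.**

### 5.2 The oracle

Let $\nu_t$ be the law of $Y_t$ when $X$ is uniform on $\{\pm1\}^d$. For $x\in\{\pm1\}^d$, the density of $N(tx,tI)$ with respect to $\nu_t$ is

$$\ell(x,y)=\prod_i\frac{e^{x_iy_i}}{\cosh y_i}.$$

This does not depend on $t$. We use the same notation $\ell$ for a single block. Define

$$w_v(y)=\int\ell(x,y)\,dP_v(x),\qquad p_a(y)=\int\ell(x,y)\,d\mu_a(x),\qquad m_a(y)=\frac{\int x\,\ell(x,y)\,d\mu_a(x)}{p_a(y)}.$$

Under the target, $Y_t$ has law $p_L\,d\nu_t$, and its exact denoiser is $m_L$.

The oracle stops at the first level for which the query shows no strong evidence:

$$\tau(y)=\min\Big(\{a\in[L]:p_a(y)\le Bp_{a-1}(y)\}\cup\{L\}\Big),\qquad\hat m(t,y)=m_{\tau(y)}(y).$$

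By (7) and Markov's inequality, for every fixed $y$,

$$\Pr[p_a(y)>Bp_{a-1}(y)\mid\mathcal F_{a-1}]\le1/B.\tag{8}$$

This inequality will give hardness. The main task is to prove that the oracle is accurate.

### 5.3 A true sample shows evidence for the levels in order

Fix $t>0$. The *planted experiment* draws the instance, a uniform root-to-leaf path $v_0,\dots,v_L$, a point $X\sim P_{v_L}$, and $Y\sim N(tX,tI)$. Given the instance, $Y$ has the law of $Y_t$. Define

$$I_a=\ln\frac{w_{v_a}(Y)}{w_{v_{a-1}}(Y)},\qquad G_a=I_a-\ln N_a .$$

**Lemma 5.** For every $t>0$ and $1\le a<L$,

$$\Pr[G_{a+1}>G_a-6\lambda]\le1/B.$$

For $t=T$, we also have $\Pr[G_L<4\lambda]\le1/B$.

*Proof.* Condition on the $r$ indices used to generate $X$. They are independent of the inner codes. Write $Y^{(j)}$ for block $j$ of $Y$. The pairs $(x_j,Y^{(j)})$ are then independent over $j$.

List the indices of block $j$ so that, for every $h$, the first $2^h$ are those that agree with the true index outside the last $h$ bits. Let $V_i$ be the value of $\ell(x_j(\cdot),Y^{(j)})$ at the $i$-th index.

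Given $Y^{(j)}=y$, the codewords are independent. The true codeword has density $\ell(\cdot,y)$ with respect to the uniform distribution, and all others are uniform. So the $V_i$ have the law $\mathbb E^*$ of Lemma 4, where the base variable is $\ell(x,y)$ for uniform $x\in\{\pm1\}^q$.

Write $Z_h^{(j)}$ and $\xi_h^{(j)}$ for the variables of that lemma. By construction, $w_{v_a}(Y)=\prod_jZ^{(j)}_{o_j+L-a}$. With $h_j=o_j+L-a$, it follows that

$$I_{a+1}-I_a=\sum_j\big(\xi^{(j)}_{h_j}-\xi^{(j)}_{h_j+1}\big).$$

All the $Y^{(j)}$ have the same law. Averaging Lemma 4(a) over that law gives one sequence $\bar\alpha_h\ge0$, valid for every block, with sum at most $260$. Each value of $h_j$ occurs at most $\lambda$ times. Therefore

$$\mathbb Ee^{(I_{a+1}-I_a)/4}\le\prod_j(1+\bar\alpha_{h_j})\le e^{260\lambda}.$$

By Markov's inequality, $I_{a+1}-I_a\le1044\lambda$ except with probability $1/B$. Since $\ln N_{a+1}-\ln N_a=1050\lambda$, the first claim follows.

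Now let $t=T$. We have $I_L=\sum_j\xi^{(j)}_{o_j+1}$. The average over $Y^{(j)}$ of the quantity $\mathbb E\sqrt{V_1}$ in Lemma 4(b) is $\rho^q$. So Lemma 4(b) and (6) give

$$\mathbb Ee^{-I_L/2}\le(1.1/\sqrt2)^r\le e^{-r/4}.$$

Hence $\Pr[I_L<r/4]\le e^{-r/8}\le1/B$. Finally, $r/4\ge1250\lambda L\ge\ln N_L+4\lambda$. ∎

**Lemma 6.** For every $t>0$, the planted experiment has an event $\mathcal E$ of probability at least $1-2L/B$ on which the following hold for all $a\in[L]$.

1. If $G_a\ge4\lambda$, then $p_a(Y)>Bp_{a-1}(Y)$.
2. If $G_a>-2\lambda$, then $\tau(Y)\ge a$.

*Proof.* Let $S_a=w_{v_a}(Y)/(N_1\cdots N_a)$. Then $p_a(Y)\ge S_a$ and $S_a/S_{a-1}=e^{G_a}$.

Condition on the inner codes, the planted path, its labels, and $Y$. The labels off the path are still independent and uniform.

Take a node $v$ of depth $a$ whose last ancestor on the path is $v_b$, possibly $v$ itself. By (7), $w_v(Y)$ has conditional mean $w_{v_b}(Y)$. Such nodes make up at most a $1/(N_1\cdots N_b)$ fraction of depth $a$. So $p_a(Y)$ has conditional mean at most $\sum_{b=0}^aS_b$.

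Let $\mathcal E$ be the event that

$$G_{a+1}\le G_a-6\lambda\quad(1\le a<L),\qquad p_a(Y)\le B\sum_{b=0}^aS_b\quad(0\le a<L).$$

Lemma 5 and Markov's inequality give $\Pr[\mathcal E]\ge1-2L/B$.

Suppose $\mathcal E$ holds and $G_a\ge4\lambda$. Then $G_b\ge4\lambda$ for all $b\le a$, so $S_0\le\dots\le S_{a-1}$. Hence $p_{a-1}(Y)\le BLS_{a-1}$, while $p_a(Y)\ge S_a\ge B^4S_{a-1}$. Since $L\le B$, statement 1 follows.

If $\mathcal E$ holds and $G_a>-2\lambda$, then $G_b\ge4\lambda$ for every $b<a$. Applying statement 1 to each such $b$ gives statement 2. ∎

### 5.4 Accuracy of the oracle

**Lemma 7.** For every $t>0$, the expectation of $\operatorname{err}(t)$ over the instance is at most $20dL^2/B$.

*Proof.* For $f:\{\pm1\}^d\to[-1,1]$, define $w_v^f$ and $p_a^f$ like $w_v$ and $p_a$, with an extra factor $f(x)$ in the integral. Note that $|w_v^f|\le w_v$. We claim that for $2\le a\le L$,

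$$\mathbb E\int|p_a^f-p_{a-1}^f|\,\mathbf 1[\tau<a]\,d\nu_t\le5L/B.\tag{9}$$

Fix $y$ and condition on $\mathcal F_{a-1}$. This determines whether $\tau(y)<a$.

Let $v$ have depth $a-1$. Over its $N_a$ children $v'$, the pairs $(w_{v'},w^f_{v'})$ are i.i.d. with mean $(w_v,w_v^f)$. Call $v'$ *heavy* if $w_{v'}>N_aB^{-2}w_v$, and *light* otherwise. Split the average $N_a^{-1}\sum_{v'}w_{v'}^f$ into its light and heavy parts.

The light part has variance at most

$$N_a^{-1}\,\mathbb E[w_{v'}^2;\ v'\text{ light}]\le B^{-2}w_v^2 .$$

So its expected absolute deviation from its mean is at most $w_v/B$. The heavy part has expected absolute deviation at most $2\,\mathbb E[w_{v'};\ v'\text{ heavy}]$.

Now average over $v$, multiply by $\mathbf 1[\tau(y)<a]$, integrate over $y$, and take expectations. The light parts contribute at most $B^{-1}\mathbb E\int p_{a-1}\,d\nu_t=1/B$.

For the heavy parts, (7) shows that in the planted experiment $Y$ has density $w_{v_a}$ given $\mathcal F_a$ and $v_a$. Moreover, $v_a$ is heavy at $Y$ exactly when $G_a>-2\lambda$. By Lemma 6, the heavy parts contribute at most

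$$2\Pr[\tau(Y)<a,\ G_a>-2\lambda]\le4L/B.$$

This proves (9).

Since $p_L^f-p_\tau^f=\sum_{a=2}^L(p_a^f-p_{a-1}^f)\mathbf 1[\tau<a]$, we obtain

$$\mathbb E\int|p_L^f-p_\tau^f|\,d\nu_t\le5L^2/B.\tag{10}$$

Take $f(x)=x_i$. Then

$$p_L\,(m_{L,i}-m_{\tau,i})=(p_L^f-p_\tau^f)+m_{\tau,i}\,(p_\tau-p_L).$$

All coordinates of $m_L$ and $m_\tau$ lie in $[-1,1]$, so

$$p_L\,(m_{L,i}-m_{\tau,i})^2\le2|p_L^f-p_\tau^f|+2|p_L-p_\tau|.$$

Integrate, apply (10) to $f$ and to the constant function $1$, and sum over $i$. ∎

**Lemma 8.** With probability at least $1-20/Q^2$, the oracle satisfies (1) for all $t$ simultaneously.

*Proof.* The function $\|\hat m-m_L\|^2$ does not depend on $t$ and is at most $4d$. For $t\le Q^{-4}$ we have $4d\le\varepsilon^2/t$, so (1) holds. For larger $t$ it suffices to show $\operatorname{err}(t)\le Q^{-3}$, because $Q^{-3}\le\varepsilon^2/T$.

Consider the multiples of $Q^{-10}$ in $[Q^{-4},T]$. There are at most $Q^{11}$ of them. By Lemma 7 and Markov's inequality, $\operatorname{err}\le Q^{-4}$ at all these points, except with probability

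$$Q^{15}\cdot20dL^2/B\le20/Q^2.$$

For any $t\in[Q^{-4},T]$, let $t'$ be the largest grid point not exceeding $t$. Put $\theta=(t-t')/t'\le Q^{-6}$. For $x\in\{\pm1\}^d$,

$$\mathrm{KL}\big(N(tx,tI)\,\|\,N(t'x,t'I)\big)=\frac d2\big(\theta-\ln(1+\theta)\big)+\frac{d(t-t')^2}{2t'}\le dQ^{-12}.$$

So the laws of $Y_t$ and $Y_{t'}$ are within total variation distance $\sqrt d\,Q^{-6}$. Therefore $\operatorname{err}(t)\le Q^{-4}+4d^{3/2}Q^{-6}\le Q^{-3}$. ∎

### 5.5 Hardness

For $a<L$, let $O_a(y)=m_{\min(\tau(y),a)}(y)$. This oracle is $\mathcal F_a$-measurable. It differs from $\hat m$ only if $p_a(y)>Bp_{a-1}(y)$. By (8), Lemma 3 applies.

Let $A=\{y:p_L(y)>Bp_{L-1}(y)\}$. By (8), an $\mathcal F_{L-1}$-measurable point lies in $A$ with probability at most $1/B$. So the output $\widehat Y$ of an algorithm with fewer than $L$ rounds satisfies

$$\Pr[\widehat Y\in A]\le LQ/B.$$

On the other hand, Lemmas 5 and 6 give

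$$\Pr[Y_T\notin A]\le3L/B.$$

Both probabilities are averaged over the instance. Thus the expectation over the instance of $1-d_{\rm TV}(\widehat Y,Y_T)$ is at most $4Q^2/B$. By Markov's inequality, the distance is at least $1-1/Q$ except with probability $4Q^{-17}$. Together with Lemma 8, the total exceptional probability is at most $1/Q$.

### 5.6 Near-isotropy

Let $X,X'$ be independent samples from $\mu$ given the instance. In any fixed block they use the same index with probability at most $2^{-D}$.

If their indices differ in the block containing coordinate $i$, then, over the random inner code, $X_i$ is a uniform sign. It is independent of $X'$ and of the other coordinates of $X$. This independence always holds when $i$ lies outside the blocks.

Therefore $\mathbb E[X_iX_i']\le2^{-D}$, and $\mathbb E[X_iX_kX_i'X_k']\le2^{-D}$ for $i\ne k$. Summing over coordinates,

$$\mathbb E\|\mathbb E_\mu X\|^2\le d\,2^{-D},\qquad\mathbb E\|\mathbb E_\mu XX^\top-I\|_F^2\le d^2\,2^{-D}.$$

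For polynomial $Q$ we have $D=\Omega(\sqrt{d/\log d})$. Markov's inequality now gives the last assertion of Theorem 1. ∎

## 6. Parallel search: proof of Theorem 2

### 6.1 Lower bound

Here too all levels use the same coordinates. The difficulty of a query at every level is governed by one number, the size of the queried set.

Let $L=\lfloor\frac19\sqrt{n/\ln Q}\rfloor$, and assume $L\ge1$. Put $B=Q^4$ and $w=\lfloor n/(2L)\rfloor$. Then

$$w\ge\frac n{4L}\ge20L\ln Q\ge(2L+1)\log_2B.\tag{11}$$

A *random block* is the set of values of $w$ independent uniform draws from $[n]$. For each $a\in[L]$, let $\mathcal B_a$ be a list of $B^{2a}$ random blocks. All blocks are independent.

Say that $S$ *passes level $a$* if some block in $\mathcal B_a$ is disjoint from $S$. Declare $S$ independent if it passes every level. This family contains $\emptyset$ and is closed under subsets.

Let $\mathcal F_a$ be generated by $\mathcal B_1,\dots,\mathcal B_a$. Let $O_a$ test only the first $a$ levels.

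A random block avoids a fixed set $S$ with probability $\theta(S)=(1-|S|/n)^w$. Condition on $\mathcal F_{a-1}$ and consider two cases.

* Suppose $\theta(S)B^{2a}\le1/B$. Then $S$ fails level $a$ except with probability $1/B$. When it fails, both $O_a$ and the true oracle answer "dependent".
* Otherwise, $\theta(S)B^{2b}>B$ for every $b>a$. Then $S$ passes all levels above $a$ except with probability $Le^{-B}\le1/B$. When it passes them, the two oracles agree.

So Lemma 3 applies.

Now let $S$ be a maximal independent set. Choose from each level a block that avoids $S$. The complement of the union of these blocks is independent and contains $S$, so it equals $S$. Hence $|S|\ge n-Lw\ge n/2$.

An $\mathcal F_{L-1}$-measurable set of size at least $n/2$ passes level $L$ with probability at most $B^{2L}2^{-w}$. By (11), this is at most $1/B$.

By Lemma 3, an algorithm with fewer than $L$ rounds therefore succeeds with probability at most $LQ/B\le Q^{-2}$, averaged over the system. For some fixed system, the success probability is no larger. ∎

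### 6.2 Upper bound

We guess many random continuations, verify them in parallel, and keep the best one. With a single continuation, this is the algorithm of [KUW88].

For an independent set $I$, its *candidates* are

$$V(I)=\{v\notin I:I\cup\{v\}\text{ is independent}\}.$$

Adding a candidate to $I$ strictly shrinks the candidate set. Let $\kappa=\frac18\ln Q$. Start with $I=\emptyset$, and find $V(I)$ in one round. Then repeat the following step, with $m=|V(I)|$.

If $m\le4\kappa$, query $I\cup P$ for all $2^m\le Q$ subsets $P\subseteq V(I)$. Output a largest independent set among them.

Otherwise, let $k=\lfloor\sqrt{m\kappa}\rfloor\le m/2$. Draw $J=\lfloor Q/n^2\rfloor$ independent uniform orderings of $V(I)$. For each prefix $P$ of length at most $k$ of each ordering, and each $v\in V(I)\setminus P$, query $I\cup P\cup\{v\}$.

These are at most $Q$ queries. They determine which sets $I\cup P$ are independent, and they determine the candidates of each such set. Replace $I$ by an independent $I\cup P$ with the fewest candidates.

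To analyze this step, expose one ordering element by element. Suppose the current $I\cup P$ is independent and has more than $m-k$ candidates. Then the next element is a candidate with probability at least $1-k/m$. After at most $k$ consecutive successes, at most $m-k$ candidates remain.

So one ordering removes at least $k$ candidates with probability at least

$$(1-k/m)^k\ge e^{-2k^2/m}\ge Q^{-1/4}.$$

Since $J\ge\lfloor\sqrt Q\rfloor$, all the orderings fail with probability at most $e^{-\Omega(Q^{1/4})}\le e^{-\Omega(n)}$.

Each successful round decreases $\sqrt m$ by at least $k/(2\sqrt m)\ge\sqrt\kappa/4$. By a union bound, the algorithm finishes within $4\sqrt{n/\kappa}+2$ rounds with probability $1-e^{-\Omega(n)}$. ∎
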